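# From the ABC Flow to all Knots and Links

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that, for a set of parameters with nonempty interior, the Arnold–Beltrami–Childress flow has closed orbits realising every isotopy class of oriented links in the three-torus. These links are present as soon as the stagnation points of the flow vanish in a saddle-node bifurcation. We locate them by following the pleats which two unstable manifolds make across two stable manifolds. Flattening the pleats then shows that every knot in the three-torus is the core of a vortex tube in some ABC flow.

This paper concerns the closed orbits of the *ABC field* $X$ on the flat torus $T^3=(\mathbb R/2\pi\mathbb Z)^3$:
$$\dot x=A\sin z+C\cos y,\qquad \dot y=B\sin x+A\cos z,\qquad \dot z=C\sin y+B\cos x .$$
Since $\operatorname{curl}X=X$, this is a steady solution of the Euler equations, and its orbits are both stream lines and vortex lines.

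**Main Theorem:** *There is an $\epsilon>0$ such that, whenever*
$$0<A<\epsilon C\qquad\text{and}\qquad \sqrt{A^2+C^2}<B\le C+2A,$$
*every oriented link in $T^3$ is isotopic to a union of hyperbolic closed orbits of $X$.*

Arnold [2] proposed these fields as candidates for steady flows with complicated stream lines; see [3] for their basic properties. Melnikov's method has produced horseshoes in near-integrable cases [17], and orbits which escape along the separatrices are known for $B=C$ and small $A$ [14]. These results do not address knot types.

Etnyre and Ghrist [8] obtained a steady flow with all knots and links by cutting a horseshoe out of an ABC flow and re-embedding it in $S^3$, at the cost of changing the metric. They asked for a Euclidean example. On $\mathbb R^3$, Enciso and Peralta-Salas supplied one by approximation theory [4], and went on to construct knotted vortex tubes [5]; see also [6] for random fields. On the flat torus, the closest result is that of Enciso, Peralta-Salas and Torres de Lizaur [7]. It realises any given link *contained in a ball* by vortex lines or tubes of a curl eigenfield, whose eigenvalue must be taken large depending on the link.

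To our knowledge it has remained open whether a single steady flow on the flat torus can carry all links, even all those contained in a ball. The Main Theorem gives an explicit such flow. It has the lowest positive eigenvalue of curl, and no restriction is placed on the link.

Our point of departure is the work of Ghrist and Young [13] on the Shil'nikov saddle-node. They read the knotting of the orbits born at that bifurcation from the way an unstable set pleats across a stable set, and observe that adjacent intersections in a pleat differ in twist by a half turn. We find a volume-preserving, heteroclinic form of this configuration in the ABC family (§2), and determine which links it carries (§3, §4). The half turn is what produces vortex tubes (§5).

# 1 Introduction

Links are tame and oriented, have finitely many components, and are taken up to ambient isotopy. Write $T^3=T^2\times S^1$. The *projection* of a curve is its image in $T^2$, and $z$ is its *height*. The *rise* of an arc is the real number $\int dz$.

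**Definition 1.1** A vector field on $T^3$ is *universal* if every link in $T^3$ is isotopic to a union of its closed orbits.

We use three standard results from dynamics.

**Theorem 1.2 (Fenichel [10])** *Suppose that one member of a smooth family of vector fields on a 3-manifold has a circle of zeros with normal eigenvalues $1$ and $-1$. For each finite $r$, the circle and its local stable and unstable manifolds persist for nearby parameters, and are $C^r$ jointly in the point and the parameters.*

**Theorem 1.3 (see [11])** *Let $\Lambda$ be a finite union of hyperbolic closed orbits and transverse heteroclinic orbits between them. The maximal invariant set $\Lambda'$ of a small closed neighbourhood of $\Lambda$ is hyperbolic, with a continuous splitting. Given $\delta>0$, every closed chain of orbit segments in $\Lambda$, with durations at least one and sufficiently small jumps, is $\delta$-close after reparametrisation to a closed orbit, possibly multiply covered. Under $C^1$-small perturbations, $\Lambda'$ persists up to an orbit equivalence which depends continuously on the perturbation.*

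**Theorem 1.4 (Rüssmann [15], Herman; see [9])** *Suppose that a real-analytic area-preserving map of a surface has a fixed point with multipliers $e^{\pm2\pi i\rho}$, where $\rho$ is Diophantine. Then the point is surrounded by arbitrarily small smooth invariant circles.*

# 2 The Saddle-node in the ABC Family

Rescale time so that $C=1$, and put $B=1+\lambda A$ with $0\le\lambda\le3$. Throughout, $A>0$ is small, independently of $\lambda$. The Main Theorem concerns the range
$$\lambda_0<\lambda\le 2,\qquad \lambda_0=(\sqrt{1+A^2}-1)/A .$$

With $\psi=B\cos x+\sin y$, the equations read $\dot x=\psi_y+A\sin z$, $\dot y=-\psi_x+A\cos z$, $\dot z=\psi$. Hence
$$\dot\psi=A(\dot x\cos z-\dot y\sin z).\tag{1}$$

## 2.1 Local structure

Set $x=\pi(a-b)$ and $y=\pi(a+b)-\pi/2$. Then $T^2$ is the $(a,b)$-plane modulo the vectors $(1,1)$ and $(1,-1)$, and at $A=0$ the field is
$$\dot a=\tfrac1\pi\sin\pi a\cos\pi b,\qquad \dot b=-\tfrac1\pi\cos\pi a\sin\pi b,\qquad \dot z=2\sin\pi a\sin\pi b .\tag{2}$$
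The separatrices of the planar flow form the integer grid. In $T^2$ this grid has two vertices, $P=(0,0)$ and $Q=(1,0)$, and four directed edges, which we name by compass direction. The edges $\mathsf E,\mathsf W$ run from $P$ to $Q$, parallel to the $a$-axis. The edges $\mathsf N,\mathsf S$ run from $Q$ to $P$. For all parameters, $P$ and $Q$ are critical points of $\psi$, with values $\lambda A$ and $-\lambda A$.

At $A=0$, the vertical circles over $P$ and $Q$ consist of zeros with normal eigenvalues $\pm1$. Theorem 1.2, with $r=5$, continues them to invariant circles $\Gamma_P$ and $\Gamma_Q$, at distance $O(A)$.

**Lemma 2.1** *For $\lambda>\lambda_0$ the field has no zeros, $\Gamma_P$ is an ascending closed orbit, and $\Gamma_Q$ is a descending one.*

*Proof:* At a zero we have $\cos^2y=A^2\sin^2z$, $B^2\sin^2x=A^2\cos^2z$ and $\sin^2y=B^2\cos^2x$. These give $B^2-1=A^2\cos2z$, which is impossible for $\lambda>\lambda_0$. The sign of $\dot z$ on each circle is therefore constant for $\lambda\in(\lambda_0,3]$. It can be read off at $\lambda=2$ from $\dot z=\psi=\pm\lambda A+O(A^2)$. □

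At $\lambda=\lambda_0$, each circle carries two degenerate zeros, at heights $0$ and $\pi$, which are saddles in the normal directions. These play the role of the saddle-node in [13].

## 2.2 Global connections

Along an edge $e$, let $\xi\in[0,1]$ be the grid coordinate in the direction of $e$. Let $\eta$ be the transverse grid coordinate, positive on the side where $\sin\pi a\sin\pi b>0$. For $\xi\le 4/5$, the unstable manifold of the initial circle is a graph $\eta=g^u(\xi,z)$. For $\xi\ge1/5$, the stable manifold of the terminal circle is a graph $\eta=g^s(\xi,z)$. Both functions are $O(A)$ in $C^4$. Put
$$d^u=\eta-g^u,\qquad d^s=\eta-g^s,\qquad D_e(z)=g^u(\tfrac12,z)-g^s(\tfrac12,z).$$

**Lemma 2.2** *For each edge there are a sign and a constant $c_e$ such that, as $A\to0$,*
$$\frac{2\pi}{A}D_e(z)\longrightarrow\pm\bigl(2\lambda-\pi\sqrt2\cos(z-c_e)\bigr)$$
*in $C^1$, uniformly for $\lambda\in[0,3]$.*

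*Proof:* The function $D_e$ is $C^5$ in $(z,A,\lambda)$ and vanishes at $A=0$. It therefore suffices to find the pointwise limit.

Suppose that $e$ starts at $P$. On the local unstable manifold of $\Gamma_P$, the function $(\psi-\lambda A)/A$ is Lipschitz uniformly in $A$, because its numerator vanishes identically at $A=0$. On $\Gamma_P$ itself it is $O(A)$. Take the point of the unstable manifold with $\xi=1/2$ and height $z$, and integrate (1) backwards for a time $T$. Let $A\to0$, and then $T\to\infty$. Since the limiting orbit has constant height, the value of $\psi/A$ at our point tends to
$$\lambda+\tfrac12(x_e\cos z-y_e\sin z),$$
where $(x_e,y_e)=(\pm\pi,\pm\pi)$ is the displacement along $e$. The same argument on the stable manifold of $\Gamma_Q$ gives the negative of this number.

At the midpoint of the edge, $\partial\psi/\partial\eta\to2\pi$. Thus $2\pi D_e/A\to2\lambda+x_e\cos z-y_e\sin z$. For an edge starting at $Q$, replace $\lambda$ by $-\lambda$. □

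For $\lambda\le2$, the limit has two simple zeros $c_e\pm\arccos(\sqrt2\lambda/\pi)$, where the arccosine lies in $[0.4,\pi/2]$. So each edge carries two transverse heteroclinic orbits $\gamma_e^\pm$, at which $D_e'$ has opposite signs. This pair is the *pleat* over $e$. For $1/4\le\xi\le3/4$, the heights of $\gamma_e^\pm$ are interior to the disjoint arcs
$$I_e^\pm=c_e\pm[\tfrac14,2]\subset S^1 .$$

We now straighten the invariant manifolds. Choose a smooth function $\chi(\xi)\in[0,1]$, equal to $0$ for $\xi\le1/3$ and to $1$ for $\xi\ge2/3$. The graphs $\eta=(1-\chi)g^u+\chi g^s$ over $\mathsf E$ and $\mathsf W$ join to form a torus close to $\{b\in\mathbb Z\}$. Those over $\mathsf N$ and $\mathsf S$ form a torus close to $\{a\in\mathbb Z\}$. Subtract the two graph functions from $b$ and $a$ respectively, cutting them off between distances $1/10$ and $1/8$ from the grid lines. This change of coordinates preserves $z$ and is $O(A)$-close to the identity in $C^4$. We use the new coordinates from now on, keeping $d^u$ and $d^s$ as the same functions on $T^3$.

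The *rectangle* of $e$ is $R_e=\{1/4\le\xi\le3/4,\ |\eta|\le1/4\}$. There $\dot\xi$ is bounded below by a positive constant, and
$$\eta=(1-\chi)\,d^u+\chi\,d^s\qquad\text{for }|\eta|\le1/16.\tag{3}$$
The *square* of a vertex is $\{|u|,|s|\le1/4\}$, where $u$ and $s$ are the centred grid coordinates along the outgoing and incoming edges. The surfaces $u=0$ and $s=0$ are invariant there. Comparison with (2) gives
$$\dot u=\alpha u,\qquad\dot s=-\beta s,\qquad \dot z=\omega(z)+O(|u|+|s|),\tag{4}$$
where $\alpha,\beta$ are $C^1$ functions with values in $[1/2,2]$. For $\lambda>\lambda_0$, the function $\omega$ does not vanish, and both circles are hyperbolic closed orbits.

## 2.3 Passages

Fix $A$ for the rest of the paper. A *passage* is an orbit segment over a square which runs from $|s|=1/4$ to $|u|=1/4$. It stays in one open quadrant. The next lemma says that its rise determines its distance from the grid.

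**Lemma 2.3** *Let $\lambda>\lambda_0$. For each vertex there is a $\nu>0$ such that a passage of rise $\ell$ has duration $O(1+|\ell|)$ and satisfies*
$$\log|us|=-\nu|\ell|+O(1)$$
*at all of its points. The same estimate holds for $\log|d^u|$ over the following rectangle, and for $\log|d^s|$ over the preceding one, while $|\eta|\le1/16$. Neither of these functions changes sign there. The constants are uniform for $\lambda$ in compact subsets of $(\lambda_0,3]$.*

*Proof:* By (4), $\int(|u|+|s|)\,dt\le1$ along a passage. Hence $\ell=\int\omega(z)\,dt+O(1)$. This bounds the duration, and shows that $\operatorname{sign}(\omega)\,\ell=|\ell|+O(1)$.

Let $\Phi_\alpha$ and $\Phi_\beta$ be primitives of $\alpha(0,0,z)/\omega(z)$ and $\beta(0,0,z)/\omega(z)$. The flow preserves volume, so the multipliers of the closed orbit have product one. Both primitives are therefore of the form $\operatorname{sign}(\omega)\,\nu z+O(1)$, with the same $\nu>0$. The functions $\log|u|-\Phi_\alpha(z)$ and $\log|s|+\Phi_\beta(z)$ have time derivatives $O(|u|+|s|)$, so they vary by $O(1)$. It follows that $\log|us|$ varies by $O(1)$, and that $\log|u|=-\nu|\ell|+O(1)$ at the entrance.

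At the exit we have $|d^u|=|s|$. The next rectangle is crossed in bounded time, and $\dot d^u=O(|d^u|)$ there because $d^u=0$ is invariant. The argument for $d^s$ is the same in backward time. □

# 3 Twist and Pleats

In this section and the next, fix $\lambda\in(\lambda_0,2]$. Let $\Lambda$ be the union of $\Gamma_P$, $\Gamma_Q$ and the eight orbits $\gamma_e^\pm$. Its local unstable manifolds form the analogue of the *pretemplate* of [13].

Orient the unstable line of each circle, modulo $X$, by $\partial_u$. Put $\sigma(\gamma_e^\pm)=1$ if the continuous unstable line field along $\gamma_e^\pm$ carries the orientation of the initial circle to that of the terminal circle, and put $\sigma(\gamma_e^\pm)=-1$ otherwise. By continuity of the splitting, the multipliers of a closed orbit which closely shadows a chain in $\Lambda$ have sign $\prod\sigma(\gamma)$, the product being over the heteroclinic orbits in the chain. The following is the counterpart of [13, Lemma 3.8].

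**Lemma 3.1** $\sigma(\gamma_e^+)=-\sigma(\gamma_e^-)$.

*Proof:* The unstable annulus of the initial circle meets $\{\xi=1/2\}$ in a circle. Let $v$ be the tangent field of the latter with $dz(v)=1$. The frame $(X,v)$ gives the annulus the same orientation at $\gamma_e^+$ as at $\gamma_e^-$.

The derivative of $d^s$ along $v$ is $D_e'$. So at these two orbits, $v$ points to opposite sides of the stable manifold of the terminal circle. The linearised flow preserves sides. Modulo $X$, the direction of $v$ therefore tends to $\partial_u$ along one orbit and to $-\partial_u$ along the other. □

We next describe links which can be moved onto closed orbits near $\Lambda$.

**Definition 3.2** An *edge arc* is a graph $(\eta(\xi),z(\xi))$ over $1/4\le\xi\le3/4$ in some $R_e\times S^1$, with $|\eta|<1/4$, directed by increasing $\xi$. A *corner arc* is an arc which projects injectively to an open quadrant of a square, and runs from $|s|=1/4$ to $|u|=1/4$.

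Given positive numbers $\ell_0$ and $G$, consider the following conditions on a link.

**L1** Each component consists alternately of edge arcs and corner arcs. The corner arcs have disjoint projections, so those in any one quadrant are nested.

**L2** Each edge arc over $R_e$ has a *label* $\pm$, and its heights lie in $I_e^\pm$. Edge arcs with the same label have disjoint projections.

**L3** Corner arcs have rise at least $\ell_0$ at $P$, and at most $-\ell_0$ at $Q$. Of two corner arcs in the same quadrant, the one nearer the vertex has the greater absolute rise, by at least $G$.

**Proposition 3.3** *If $\ell_0$ and $G$ are sufficiently large, then every link satisfying **L1–L3** is isotopic to a union of closed orbits in $\Lambda'$. These orbits shadow the $\gamma_e^\pm$ prescribed by the edges and labels, and their passages have the rises of the corresponding corner arcs to within $4$.*

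*Proof:* Replace each edge arc by the heteroclinic orbit with its label. Follow that orbit forwards and backwards until it is very close to the circles, and join consecutive orbits by running along the circles. Once $\ell_0$ is large, we can choose the number of turns so that the height function over each square is homotopic to that of the corner arc, with endpoints confined to the relevant arcs $I_e^\pm$. The bound on $\ell_0$ does not depend on the link.

Theorem 1.3 gives one closed orbit for each component. It consists of passages through the prescribed quadrants, and of edge arcs with $|\eta|\le1/16$ and heights in the prescribed $I_e^\pm$. These arcs have length less than $2$, so each rise has changed by less than $4$.

Take $G$ large compared with the constants in Lemma 2.3, and consider two corner arcs in one quadrant. The passage corresponding to the one nearer the vertex has all its values of $|us|$ smaller than all those of the other passage. The same is true of $|d^u|$ over the next rectangle, and of $|d^s|$ over the previous one. In particular, the passages have disjoint projections, nested in the same order as the corner arcs.

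Now take two edge arcs of the link over $R_e$ with the same label, and number them so that $\eta_1>\eta_2$. They come either from the same quadrant, or from quadrants on opposite sides of $e$. In both cases the corresponding orbit segments satisfy $d^u_1>d^u_2$ for every $\xi$. Looking at the other end gives $d_1^s>d_2^s$. By (3), the orbit segments also satisfy $\eta_1>\eta_2$ for every $\xi$. Thus the orbits satisfy **L1** and **L2** with the same orderings as the link. In particular they are simple and mutually disjoint.

Move the projections of the corner arcs onto those of the passages, by an isotopy of $T^2$ which preserves the squares and the coordinate $\xi$ in the rectangles. Then interpolate linearly between the lifted heights of the two links, and between their functions $\eta(\xi)$. No intersection occurs: corner arcs keep disjoint projections, edge arcs with equal labels keep their order in $\eta$, and edge arcs with different labels keep disjoint heights. □

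# 4 Universal Flows

Ghrist and Young conclude by finding a universal template in the sense of [12], which accounts for the links in $\mathbb R^3$. To reach all links in $T^3$, we instead arrange **L1–L3** directly.

A *connector* is a corner arc at $P$, followed by an edge arc over $\mathsf E$ or $\mathsf W$, followed by a corner arc at $Q$. We name it by the edge it comes from, the edge it follows, and the edge it enters. Six types will suffice.

| type | $\mathsf{SEN}$ | $\mathsf{NWS}$ | $\mathsf{NES}$ | $\mathsf{SWN}$ | $\mathsf{NEN}$ | $\mathsf{SWS}$ |
|---|---|---|---|---|---|---|
| quadrant at $P$ | ne | sw | se | nw | se | nw |
| quadrant at $Q$ | nw | se | sw | ne | nw | se |

The first four are *U-turns* and the last two are *stairs*. Any numbers of parallel copies can be drawn with disjoint projections. From south to north, the order over $\mathsf E$ is $\mathsf{NES},\mathsf{NEN},\mathsf{SEN}$, and the order over $\mathsf W$ is $\mathsf{NWS},\mathsf{SWS},\mathsf{SWN}$.

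Each quadrant is used by one type of U-turn and at most one type of stair, and the stairs are nearer the vertex. Number the connectors of each type $j=1,2,\dots$ so that they approach $P$ as $j$ increases. Then U-turns also approach $Q$ as $j$ increases, whereas stairs recede from $Q$.

Let $o=(\frac12,\frac12)$. The rectangles $R_{\mathsf S}$ and $R_{\mathsf N}$ lie to the west and east of $o$. The U-turns $\mathsf{SEN}$ and $\mathsf{NWS}$ complete a counterclockwise circuit of $o$. The words *inner* and *outer* refer to this circuit.

**Definition 4.1** A link is in *box position* if it consists of connectors of the six types, with disjoint projections, together with two braids directed by increasing $\xi$. The braids lie in the *boxes* $R_{\mathsf S}\times(-\pi,\pi)$ and $R_{\mathsf N}\times(-\pi,\pi)$.

**Lemma 4.2** *Let $H$ be a positive integer multiple of $\pi$. Every link in $T^3$ can be put in box position so that the $j$-th stair of each type has rise $2jH$ and both ends at height $0$.*

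*Proof:* Let $\Delta=[-\frac14,\frac54]\times[\frac14,\frac34]$. This is a disc in $T^2$ containing $R_{\mathsf S}$, $o$ and $R_{\mathsf N}$. Connectors of types $\mathsf{NES}$ and $\mathsf{SWN}$ project to the oppositely directed sides of a band attached to $\Delta$, containing $(\frac32,\frac12)$. Connectors of types $\mathsf{NEN}$ and $\mathsf{SWS}$ likewise bound a second band, containing $P$. The complement of $\Delta$ and the two bands is an open disc around $Q$.

*The part outside $\Delta$.* Move the link off $\{Q\}\times S^1$, and hence off the solid torus over this open disc. For each band, make the link transverse to the annulus over a cross-cut of the band. Move the intersection points within the annulus until they have distinct projections, with the strands of each direction grouped next to the side of the band having that direction. Now stretch a collar of the annulus over the whole band.

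Outside $\Delta\times S^1$, the link then consists of connectors of these four types, with disjoint projections. An isotopy of the form $(p,z)\mapsto(p,z+t\varphi(p))$ gives them any height functions we wish. We place all their ends at height $0$, and give the stairs the stated rises.

*The strands crossing height $\pi$.* Make the link transverse to $\Delta\times\{\pi\}$. By an isotopy of $S^1$ fixing $0$, stretch a small interval around $\pi$ to $J=[1,2\pi-1]$. The link now meets $\Delta\times J$ in a braid, some of whose strands ascend and some descend. The configuration space of points of two colours in a disc is connected. So a level-preserving isotopy, damped out just beyond $J$, turns this braid into any other with the same numbers of ascending and descending strands.

Choose that other braid as follows. Take the required number of nested $\mathsf{SEN}$ connectors, prolong them slightly into $\Delta$, and let their heights run monotonically through $J$ in the required directions. Push these arcs horizontally into $\Delta$, fixing their ends. Once the link agrees with the resulting braid, undo the push. This is possible because the region between $\Delta$ and these connectors contains no other part of the projection. What remains over $\Delta$ is a tangle in the ball $\Delta\times(-\pi,\pi)$.

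*The tangle.* Near its ends, the tangle may be taken to run south in $R_{\mathsf S}$ and north in $R_{\mathsf N}$, and so counterclockwise around $o$. Apply Alexander's trick [1]: cut the clockwise portions into short segments, and throw each one across the vertical axis at $o$, over or under the rest. This fixes the ends and makes the whole tangle run counterclockwise.

Sweep a ray around $o$. At each incoming end an outermost strand appears, and at each outgoing end the outermost strand disappears. A crossing can thus be postponed past an incoming end, and moved back before an earlier outgoing end. In this way all crossings can be collected between the incoming and outgoing ends of $R_{\mathsf S}$, or between those of $R_{\mathsf N}$. This gives the two braids.

The remaining arcs over $\Delta$ are parallel and join the inner ends of the braids. Push them out of $\Delta$ to form innermost connectors of types $\mathsf{SEN}$ and $\mathsf{NWS}$. □

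Since a pleat offers only two heights, we must simplify the two braids. Call a braid diagram *layered* if its strands can be assigned to a top, a middle and a bottom layer so that each crossing involves exactly one middle strand, and the strand in the higher layer passes over. The identity and the generators of the braid group, with their inverses, are layered. So is any collection of layered diagrams placed side by side. As in [12], we spread a braid out over many loops, one letter to each.

**Lemma 4.3** *In Lemma 4.2, both braids may be taken to be layered.*

*Proof:* Write the braid in the $\mathsf S$ box, on $n$ strands, as a word of even length $m$, allowing identity letters. Add $mn$ innermost strands around the whole circuit of $o$, at heights in $(-\pi,\pi)$. Group them into blocks $1,\dots,m$ of $n$ strands each, numbered from the outside in. The original $n$ positions in the $\mathsf S$ box form block $0$.

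Replace the contents of the $\mathsf S$ box by the following braid. Each block $j\ge1$ moves out to position $j-1$. Block $0$ moves in to position $m$, passing under the odd blocks and over the even ones. This braid is layered, with block $0$ in the middle. In the $\mathsf N$ box, put the letters of the word into the new blocks, one each, in the order $m,m-1,\dots,1$.

The blocks now form a single ribbon, which crosses to the inside and spirals out through $m$ curls. The innermost curl encloses no other part of the diagram. Slide its letter out of it along the ribbon and remove the curl, at the price of a full twist. Repeat with the next curl, and so on. The twists alternate in sign and are central in the braid group, so they cancel. We are left with the original word. The new link is therefore isotopic to the old one.

Now carry out the same construction with the boxes exchanged, treating the entire contents of the $\mathsf N$ box as the word. The $\mathsf N$ braid becomes layered. The $\mathsf S$ braid only acquires layered blocks at its side, so it remains layered. The stairs are untouched throughout. □

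**Theorem 4.4** *For any $\ell_0$ and $G$, every link in $T^3$ is isotopic to one satisfying **L1–L3**. The labels over $\mathsf E$ and $\mathsf W$ may be changed at will, without altering the sequence of edges, the other labels, or the isotopy class.*

*Proof:* Apply Lemmas 4.2 and 4.3 with $H\ge G+14\pi$. Condition **L1** holds. From now on we change only heights. Since connectors take part in no crossings, any homotopy of their heights is an isotopy.

For $e=\mathsf S,\mathsf N$, choose real numbers $h^-\in(-\pi,\pi)$ and $h^+\in(h^-,h^-+2\pi)$ representing points of $I_e^-$ and $I_e^+$. Move the middle strands linearly to height $h^-$, the top strands to $h^+$, and the bottom strands to $h^+-2\pi$, dragging the connectors along. At each crossing, the lifted height of the upper strand minus that of the lower starts and ends in $(0,2\pi)$, and so stays there. The motion is therefore an isotopy in $T^3$.

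Label the middle strands $-$ and the others $+$. Strands with the same label do not cross, so **L2** holds over $\mathsf S$ and $\mathsf N$. Each end of a stair has moved by less than $3\pi$. The rise $r_j$ of the $j$-th stair thus satisfies $|r_j-2jH|<6\pi$.

Give each connector either label, and put its edge arc at a constant height in the corresponding $I_e^\pm$. This completes **L2**. If the connector has rise $r$, then its corner arcs have rises $p$ at $P$ and $-q$ at $Q$, where $q=p-r$. We are free to choose $p$ within a coset of $2\pi\mathbb Z$.

For the $j$-th U-turn of each type, choose $p\in[jk,jk+2\pi)$, where $k\ge\ell_0+G+2\pi+2\max|r|$. Then $p$ and $q$ are at least $\ell_0$, and both increase with $j$ in steps of at least $G$.

For the $j$-th stair of each type, choose $p_j\in[k'+jH,\,k'+jH+2\pi)$. Then
$$p_{j+1}-p_j>H-2\pi\ge G,\qquad q_j-q_{j+1}>(2H-12\pi)-(H+2\pi)\ge G .$$
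Finally, take $k'$ so large that the values of $p$ and $q$ on all stairs exceed $\ell_0$, and exceed those on all U-turns by $G$. By the description of the nesting at the start of this section, **L3** holds. □

*Proof of the Main Theorem:* Take $\ell_0$ and $G$ from Proposition 3.3, and apply that proposition to the link given by Theorem 4.4. □

**Corollary 4.5** *For the fields of the Main Theorem:*

1. *the sign of the multipliers can be prescribed on each component of the link;*
2. *every vector field sufficiently $C^1$-close to $X$ is universal;*
3. *regarded as a field on Euclidean $\mathbb R^3$, $X$ has closed orbits of all knot and link types.*

*Proof:* Each component contains a connector. By Lemma 3.1, changing its label changes the sign of the multipliers of that component, which proves (1).

All our orbits lie in the one hyperbolic set $\Lambda'$. Along the segment from $X$ to a nearby field they vary continuously and remain disjoint, by Theorem 1.3. This proves (2).

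For (3), place the link in a small ball of $T^3$, and lift to $\mathbb R^3$ the isotopy which carries it to closed orbits. □

# 5 From Pleats to Vortex Tubes

A *vortex tube* of $X$ is an invariant solid torus. By Lemma 2.2, the pleats have flattened and the heteroclinic orbits $\gamma^\pm_e$ have disappeared by the time $\lambda=3$. We show that a closed orbit with negative multipliers must become elliptic on the way. Continuation arguments of this kind are familiar from the work of Yorke and Alligood [16].

**Theorem 5.1** *For every knot $K$ in $T^3$ there is a nonempty open set of parameters $(A,B,C)$, for almost all of which $X$ has an elliptic closed orbit isotopic to $K$ that is the core of arbitrarily thin vortex tubes.*

*Proof:* At $\lambda=1$, realise $K$ by a closed orbit $\mathcal O$ with negative multipliers, taking $\ell_0$ large. Let $e_1,\dots,e_n$ be its successive edges, and $z_1,\dots,z_n$ its lifted heights at their midpoints. Let $Z_j$ be the component of $\mathbb R\setminus(c_{e_j}+\pi+2\pi\mathbb Z)$ which contains $z_j$.

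Let $\mathcal C$ be the set of pairs consisting of a parameter $\lambda\in[1,3]$ and a closed orbit, possibly multiply covered, with the following properties:

- it consists alternately of passages and of edge arcs over $e_1,\dots,e_n$, the latter with $|\eta|\le1/16$;
- its lifted heights at the midpoints lie in $\overline{Z}_1,\dots,\overline{Z}_n$;
- its total rise is that of $\mathcal O$.

The rise of each passage then differs from its value on $\mathcal O$ by an amount bounded independently of $\ell_0$. Lemma 2.3 bounds the periods, so $\mathcal C$ is compact.

The same lemma makes $|d^u|$ and $|d^s|$ uniformly as small as we please on the edge arcs, once $\ell_0$ is large. By (3), $|\eta|<1/16$. Also, $D_e=d^s-d^u$ is as small as we please at the midpoints. But by Lemma 2.2, $|D_e|$ is bounded away from zero at $c_e+\pi$ for all $\lambda\in[1,3]$. It is bounded away from zero at every height when $\lambda=3$, since $6>\pi\sqrt2$. Hence every member of $\mathcal C$ has its heights in the open intervals $Z_j$, and has $\lambda<3$. In particular, a continuous family of closed orbits with $\lambda\in[1,3]$ cannot leave $\mathcal C$.

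Continue $\mathcal O$ in $\lambda$ by the implicit function theorem, and let $\tau(\lambda)$ be the trace of its linearised return map. This map has determinant one, so $\tau(1)<-2$, and the continuation is locally unique and analytic wherever $\tau\ne2$. Let $[1,\lambda_*)$ be the largest interval in $[1,3]$ on which the continuation exists with $\tau<0$. By compactness there is a limiting orbit in $\mathcal C$ at $\lambda_*$, so $\lambda_*<3$. Its trace is at most $0$, so the continuation extends beyond $\lambda_*$. Maximality gives $\tau(\lambda_*)=0$.

The orbit stays simple on $[1,\lambda_*]$. Indeed, if it were a multiple cover at some parameter, the underlying simple orbit would also be nondegenerate and would continue. By uniqueness, our orbit would be a multiple cover at all nearby parameters. The set of such parameters is thus open as well as closed, and it omits $\lambda=1$. The family is therefore an isotopy, and at $\lambda_*$ we have an elliptic orbit of type $K$.

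This orbit persists and remains elliptic on a ball of parameters $(A,B,C)$. There its trace is analytic. It is not constant, because $\tau$ is analytic on $[1,\lambda_*]$ and $\tau(1)\ne\tau(\lambda_*)$. The rotation number is consequently Diophantine for almost every parameter in the ball. Theorem 1.4 gives small invariant discs of the return map, and these sweep out the required tubes. □

**Remark 5.2** The closed orbits of the Main Theorem all coexist in one flow, whereas the parameters in Theorem 5.1 depend on the knot. We do not know whether a single ABC flow has vortex tubes of all knot and link types. Our argument is also perturbative in $A$, and leaves open whether the symmetric flow $A=B=C$ is universal.

**AMS Subject Classification:** 37C27, 37C29, 57K10, 76B47.

# References

[1] J. W. Alexander, A lemma on systems of knotted curves, *Proc. Nat. Acad. Sci. USA* 9 (1923), 93–95.

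[2] V. I. Arnold, Sur la topologie des écoulements stationnaires des fluides parfaits, *C. R. Acad. Sci. Paris* 261 (1965), 17–20.

[3] T. Dombre, U. Frisch, J. M. Greene, M. Hénon, A. Mehr and A. M. Soward, Chaotic streamlines in the ABC flows, *J. Fluid Mech.* 167 (1986), 353–391.

[4] A. Enciso and D. Peralta-Salas, Knots and links in steady solutions of the Euler equation, *Ann. of Math.* 175 (2012), 345–367.

[5] A. Enciso and D. Peralta-Salas, Existence of knotted vortex tubes in steady Euler flows, *Acta Math.* 214 (2015), 61–134.

[6] A. Enciso, D. Peralta-Salas and Á. Romaniega, Beltrami fields exhibit knots and chaos almost surely, arXiv:2006.15033.

[7] A. Enciso, D. Peralta-Salas and F. Torres de Lizaur, Knotted structures in high-energy Beltrami fields on the torus and the sphere, *Ann. Sci. Éc. Norm. Supér.* 50 (2017), 995–1016.

[8] J. Etnyre and R. Ghrist, Contact topology and hydrodynamics III: knotted orbits, *Trans. Amer. Math. Soc.* 352 (2000), 5781–5794.

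[9] B. Fayad and R. Krikorian, Herman's last geometric theorem, *Ann. Sci. Éc. Norm. Supér.* 42 (2009), 193–219.

[10] N. Fenichel, Persistence and smoothness of invariant manifolds for flows, *Indiana Univ. Math. J.* 21 (1971), 193–226.

[11] T. Fisher and B. Hasselblatt, *Hyperbolic Flows*, European Mathematical Society, 2019.

[12] R. Ghrist, Branched two-manifolds supporting all links, *Topology* 36 (1997), 423–448.

[13] R. Ghrist and T. Young, From Morse–Smale to all knots and links, *Nonlinearity* 11 (1998), 1111–1125.

[14] T. McMillen, J. Xin, Y. Yu and A. Zlatoš, Ballistic orbits and front speed enhancement for ABC flows, arXiv:1606.01461.

[15] H. Rüssmann, Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition, *Ergodic Theory Dynam. Systems* 22 (2002), 1551–1573.

[16] J. A. Yorke and K. T. Alligood, Period doubling cascades of attractors: a prerequisite for horseshoes, *Comm. Math. Phys.* 101 (1985), 305–321.

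[17] X.-H. Zhao, K.-H. Kwek, J.-B. Li and K.-L. Huang, Chaotic and resonant streamlines in the ABC flow, *SIAM J. Appl. Math.* 53 (1993), 71–77.
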